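\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{mainresult}{Main Result}
\newtheorem*{mainlemma}{Main Lemma}
\newtheorem*{maincorollary}{Main Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{problem}{Problem}
\newtheorem*{remark}{Remark}

\newcommand{\MCSP}{\mathsf{MCSP}}
\newcommand{\SEP}{\mathsf{SEP}}
\newcommand{\SEL}{\mathsf{SEL}}
\newcommand{\PT}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\zero}{\mathbf{0}}

\title{Simple Circuit Extensions and the Hardness of Total MCSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

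\begin{document}
\maketitle

\begin{abstract}
Carmosino, Dang and Jackman (2026) proved that the $f$-Simple Extension Problem is in $\PT$ when the optimal circuits for $f$ have linear size, have constant fan-out, and are few and enumerable. They asked whether the fan-out condition can be relaxed, and whether other base functions make the problem hard. Hardness would carry Ilango's lower bound for the partial Minimum Circuit Size Problem over to total $\MCSP$.

We prove that the problem is hard for total functions when the base function is part of the input. We reduce $k\times k$ Clique to it, and hence to total $\MCSP$ over the DeMorgan basis, in deterministic time $2^{O(k)}$. Under the $k\times k$ Clique Hypothesis, neither problem can be solved in time $N^{o(\log\log N)}$ on inputs of length $N$. Unconditionally, $\MCSP\in\PT$ would give a $2^{O(n/\log n)}$-time algorithm for 3-SAT and a polynomial-time algorithm for partial $\MCSP$ at linear size. We do not prove $\NP$-hardness.

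We also improve the solver of Carmosino, Dang and Jackman from time $2^{O(\ell(s+m))}$ to $2^{O(s\log \ell+s+m)}$ per optimal circuit, where $s$ is the size, $\ell$ the fan-out and $m$ the number of added variables. A single polynomial-time solver for all base functions of linear size exists if and only if $\MCSP$ can be solved in time $2^{O(n+s)}$.
\end{abstract}

\section{Introduction}\label{sec:intro}

We study circuits built from fan-in two AND and OR gates and from NOT gates. In the DeMorgan basis only the binary gates count towards size, and in the Red'kin basis all gates count. We use the DeMorgan basis unless we say otherwise. We write $CC(f)$ for the least size of a circuit for $f$, and $\cF_n$ for the set of Boolean functions of $n$ variables. The \emph{Minimum Circuit Size Problem} ($\MCSP$, \cite{KC00}) asks:
\begin{quote}
Given the truth table of $f\in\cF_n$ and a number $s$, is $CC(f)\le s$?
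\end{quote}
Whether $\MCSP$ is $\NP$-hard is open. More is known about $\MCSP^*$, where the truth table may have undefined entries. Ilango \cite{Ila20} reduced a permutation version of $k\times k$ Clique to $\MCSP^*$ in time $2^{O(k)}$, and proposed extending the argument to total functions. Carmosino, Dang and Jackman \cite{CDJ26} studied the following route to such an extension.

\begin{definition}[Simple Extension]
Let $f\in\cF_n$ be \emph{non-degenerate}, meaning that it depends on all of its variables. A function $g\in\cF_{n+m}$ is a \emph{simple extension} of $f$ if
\begin{enumerate}
\item $g$ is non-degenerate,
\item $CC(g)=CC(f)+m$, and
\item some assignment to the last $m$ variables, called a \emph{key}, turns $g$ into $f$.
\end{enumerate}
\end{definition}

\begin{problem}[The Simple Extension Problem]
In $\SEP$ we are given the total truth tables of a non-degenerate $f$ and of $g$, and must decide whether $g$ is a simple extension of $f$. For a fixed sequence $f=\{f_n\}$, the problem $f$-$\SEP$ asks the same question about $f_n$, given $n$ and the table of $g$.
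\end{problem}

Conditions 1 and 3 are easy to check. Condition 2 can be checked by asking an $\MCSP$ oracle about $f$ and $g$ at every threshold. So $\SEP$ reduces to $\MCSP$ in polynomial time, with non-adaptive queries.

The main theorem of \cite{CDJ26} puts $f$-$\SEP$ in $\PT$ under three conditions on the optimal circuits for $f_n$: (1) their size is $O(n)$, (2) their fan-out is $O(1)$, and (3) they can be listed in time $2^{O(n)}$, up to isomorphism and permutation of inputs. That paper leaves two questions. How far can these conditions be weakened? And can the total problem be hard at all?

\subsection{Our Results and Contributions}

In $k\times k$ Clique we are given a graph on $[k]\times[k]$ and look for a clique with one vertex in each row \cite{LMS18}. The \emph{$k\times k$ Clique Hypothesis} \cite{Sze26} says that no deterministic algorithm solves this problem in time $2^{o(k\log k)}$.

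\begin{mainresult}[Theorem~\ref{thm:csp}]
There is a deterministic $2^{O(k)}$-time many-one reduction from $k\times k$ Clique to $\SEP$. Under the $k\times k$ Clique Hypothesis, neither $\SEP$ nor total $\MCSP$ can be solved in time $N^{o(\log\log N)}$ on inputs of length $N$.
\end{mainresult}

This is the bound that Ilango obtained for partial functions. The proof rests on one general construction. Say that $R$ is a \emph{projection} of $T$ if $R$ is obtained by replacing each input of $T$ by a variable or by the constant $1$.

\begin{mainlemma}[Theorem~\ref{thm:proj}]
For every $T\in\cF_r$ there is a base function $f_T$ on $O(r)$ variables, with $CC(f_T)\le CC(T)+O(r)$, such that recognizing the projections of $T$ reduces to recognizing the simple extensions of $f_T$.
\end{mainlemma}

\begin{maincorollary}[Theorems~\ref{thm:csp} and~\ref{thm:partial}]
If $\MCSP\in\PT$, then $w$-SAT on $n$ variables can be solved in time $2^{O(n/\log n)}$ for every fixed $w$, and $\MCSP^*$ can be solved in time $2^{O(n+s)}$.
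\end{maincorollary}

We also strengthen the algorithm of \cite{CDJ26}. For a circuit $F$ let $\Phi(F)=\sum_\eta\log_2(\ell_\eta!)$, where $\ell_\eta$ is the number of wires leaving node $\eta$.

\begin{mainresult}[Theorem~\ref{thm:solver}]
Given a list $L$ of the optimal circuits for $f$, up to isomorphism and permutation of inputs, simple extensions of $f$ can be recognized in time $2^{O(s+m)}\sum_{F\in L}2^{\Phi(F)}$, where $s=CC(f)$. In both bases, condition (2) can therefore be weakened to $\Phi(F)=O(n)$.
\end{mainresult}

For maximum fan-out $\ell$ this is at most $|L|\cdot\ell^{2s+1}\cdot2^{O(s+m)}$, compared with $|L|\cdot2^{O(\ell(s+m))}$ in \cite{CDJ26}. The new condition permits, for example, a constant number of nodes of fan-out $n/\log n$.

Two further results concern dropping conditions (2) and (3) altogether. One polynomial-time solver handles all base functions of linear size if and only if $\MCSP$ can be solved in time $2^{O(n+s)}$ (Theorem~\ref{thm:linear}). There is also a fixed, explicit sequence $f^\star$ of linear size such that $f^\star$-$\SEP\in\PT$ would give a $2^{O(k)}$-time algorithm for Graph Homomorphism on graphs with $O(k)$ vertices and edges (Theorem~\ref{thm:explicit}). We know of no such algorithm.

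\subsection{Related Work}

\paragraph{Hardness of $\MCSP$ and its variants.}
The partial \cite{Hir22} and multi-output \cite{ILO20} versions are $\NP$-hard under randomized reductions. Total $\MCSP$ is hard for statistical zero knowledge \cite{AD17}, and it is $\NP$-hard under quasipolynomial-time reductions given cryptographic and other assumptions \cite{HI25}. To our knowledge, ours is the first superpolynomial lower bound for total $\MCSP$ on ordinary circuits that assumes only worst-case hardness of an $\NP$-complete problem.

\paragraph{The status of ETH.}
Both \cite{Ila20} and \cite{CDJ26} state their goal in terms of the Exponential Time Hypothesis (ETH). Our reduction shows that total $\MCSP$ is ETH-hard in their sense. However, refutations of ETH were announced in October 2026, solving 3-SAT in time $2^{O(n\log\log n/\sqrt{\log n})}$; see \cite{OAI26} and the account in \cite{MIT26}. This is slower than the bound in our Main Corollary, and it does not refute the $k\times k$ Clique Hypothesis. We therefore state our results as reductions and draw the lower bound from that hypothesis.

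\paragraph{Wire detection.}
The closest earlier technique is due to Gajulapalli \cite{Gaj26}. He showed how to force a minimum circuit to contain prescribed wires, using a constant number of fresh variables per wire. He applied this to search-to-decision reductions for $\MCSP$ and to the $\Sigma_2^p$-completeness of minimizing a given circuit, where choices of wires encode an assignment. Our Lemma~\ref{lem:probe} is a version of his Wire Detection Lemma, and we prove it only to be self-contained. Encoding $k\log k$ bits in the wiring of $O(k)$ gates is Ilango's idea \cite{Ila20}. Our solver follows \cite{CDJ26}, using their $Y$-tree decomposition and their use of truth-table isomorphism.

\subsection{Discussion and Future Directions}

The statement one would most like is that $\SEP$ and $\MCSP$ are $\NP$-hard, and we fall short of it. Projections can be recognized in time $N^{O(\log\log N)}$, so our Main Lemma cannot give a stronger lower bound. In particular, we obtain nothing from the weaker assumption that 3-SAT needs time $2^{n^{1-o(1)}}$.

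In the reduction from $k\times k$ Clique, the base function depends on the graph. For a fixed sequence of base functions we prove hardness only for succinctly described instances. Our hardness proofs are for the DeMorgan basis. The complexity of $f$-$\SEP$ for the multiplexer, the candidate proposed in \cite{CDJ26}, remains open.

\subsection{Proof Techniques}

A reduction to a total function must write down the whole truth table without knowing a witness. So the table cannot depend on the witness, yet every small circuit for it must contain one.

\paragraph{Pointers.}
We feed input $j$ of $T$ through the gadget $z_j\vee(p_j\wedge x)$, where $x$ is shared by all the gadgets. After a small modification of $T$, every optimal circuit for the result reads $x$ exactly once per gadget and nowhere else. Proving this needs no knowledge of $CC(T)$ or of the optimal circuits for $T$. That is what allows $T$ to store an arbitrary graph, and it avoids the characterization of optimal circuits that earlier approaches called for.

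\paragraph{Hiding the witness.}
The extension variables create nodes $v_i=x\wedge y_i$, which all equal $x$ under the key $y=\one$. Each gadget may read any $v_i$ in place of $x$, and these choices specify a projection of $T$. Whenever the $v_i$ disagree with $x$, a flag switches off the variables $z_j$ and $p_j$. The circuit then outputs the chosen projection and reveals nothing else about the choices. We put $R(y)$ in that part of the table. Wire detection makes the circuit pay for the flag and the switches in any case, so no gate is left over to produce $R$ by other means.

\paragraph{Paper outline.}
Section~\ref{sec:hard} derives the hardness results from the Main Lemma. Appendix~\ref{app:circuits} fixes our conventions, Appendix~\ref{app:structure} proves two structural lemmas, and Appendix~\ref{app:reduction} proves the Main Lemma. Appendix~\ref{app:explicit} constructs $f^\star$. Appendix~\ref{app:solver} gives the solver and depends only on Appendix~\ref{app:circuits}, apart from its closing remark.

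\section{Hardness for Total MCSP via Simple Extensions}\label{sec:hard}

\subsection{Projections and Selections}

We write $\zero$ and $\one$ for the constant vectors, and set $y_0=1$. Thus $R\in\cF_{r'}$ is a projection of $T\in\cF_r$ if some $\pi:[r]\to\{0,\dots,r'\}$ satisfies $R(y)=T(y_{\pi(1)},\dots,y_{\pi(r)})$ for all $y$. This requires $R(\one)=T(\one)$. The following theorem is proved in Appendix~\ref{app:reduction}.

\begin{theorem}\label{thm:proj}
Let $r\ge2$ and $T\in\cF_r$. There is a non-degenerate $f_T\in\cF_{33r+2}$ with the following property. For every $R\in\cF_{r'}$ with $r'\le r$ and $R(\one)=T(\one)$, there is a function $g_{T,R}\in\cF_{34r+2}$ that is a simple extension of $f_T$ if and only if $R$ is a projection of $T$. Both truth tables can be computed from those of $T$ and $R$ in time $2^{O(r)}$. Any circuit for $T$ can be converted in polynomial time to a circuit for $f_T$ with $O(r)$ more gates.
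\end{theorem}

It is convenient to reduce through one more problem. For $\sigma:[M]\to[M]$ write $y\circ\sigma=(y_{\sigma(1)},\dots,y_{\sigma(M)})$.

\begin{problem}[Selection, $\SEL$]
Given the table of $V:\{0,1\}^M\times\{0,1\}^M\to\{0,1\}$, decide whether some $\sigma:[M]\to[M]$ satisfies $V(y,y\circ\sigma)=0$ for all $y$.
\end{problem}

\begin{lemma}\label{lem:sel}
$\SEL$ reduces to $\SEP$ in time $2^{O(M)}$. The base function has $\Theta(M)$ variables and complexity at most $CC(V)+O(M)$.
\end{lemma}

\begin{proof}
If $V(\one,\one)=1$, the answer is no. Otherwise put
\[
T(a,b)=[a=\one]\ \vee\ [a=\zero\text{ and }b\ne\zero]\ \vee\ V(a,b),\qquad R(y)=y_1\wedge\dots\wedge y_M .
\]
If $\sigma$ is a solution, then $T(y,y\circ\sigma)=R(y)$.

Conversely, suppose a substitution turns $T$ into $R$. Every $y_i$ is substituted for some coordinate of $a$. Otherwise the input whose only zero is $y_i$ would give $a=\one$, and so $T=1\ne R$. Hence $a$ is a permutation of $y$. As $R$ is symmetric, we may rename variables so that $a=y$. The input $y=\zero$ shows that no coordinate of $b$ receives the constant $1$, so $b=y\circ\sigma$ for some $\sigma$. Now $V(y,y\circ\sigma)\le R(y)=0$ for $y\ne\one$, and $V(\one,\one)=0$. Thus $\sigma$ is a solution. Apply Theorem~\ref{thm:proj} with $r=2M$.
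\end{proof}

\subsection{Reductions from Clique, SAT and Partial MCSP}

\begin{theorem}\label{thm:csp}
Fix $w\ge2$. Satisfiability of constraints of arity at most $w$, on $k$ variables with domain $[k]$, reduces to $\SEP$ in time $2^{O(k)}$. Consequently:
\begin{enumerate}
\item under the $k\times k$ Clique Hypothesis, neither $\SEP$ nor $\MCSP$ can be solved in time $N^{o(\log\log N)}$;
\item if $\SEP$ or $\MCSP$ is in $\PT$, then $w$-SAT can be solved in time $2^{O(n/\log n)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Call the variables $X_1,\dots,X_k$, and index $y$ and $b$ by $[w]\times[k]$. Let $V(y,b)=1$ exactly when one of the following holds.
\begin{enumerate}
\item[(i)] The vector $y$ is the indicator of $\{l\}\times[k]$ for some $l$, and $b\ne y$.
\item[(ii)] The vector $y$ is the indicator of a set $\{(1,i_1),\dots,(w,i_w)\}$, and there are $j_1,\dots,j_w$ with $b_{1,j_1}=\dots=b_{w,j_w}=1$ such that the assignments $X_{j_l}:=i_l$ contradict each other or violate a constraint.
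\end{enumerate}
A satisfying assignment $\alpha$ gives the solution $\sigma(l,j)=(l,\alpha_j)$.

Conversely, let $\sigma$ be a solution. By (i), it has the form $\sigma(l,j)=(l,\alpha^l_j)$. Taking all $j_l=j$ and $i_l=\alpha^l_j$ in (ii) shows that $\alpha^1=\dots=\alpha^w$. Taking $j_1,\dots,j_w$ to list the variables of a constraint shows that this assignment satisfies that constraint. Now apply Lemma~\ref{lem:sel}.

The $k\times k$ Clique problem is a case of $w=2$. The tables produced have length $N=2^{\Theta(k)}$, so $N^{o(\log\log N)}=2^{o(k\log k)}$. This proves the first consequence. For the second, take a power of two $k=O(n/\log n)$ with $k\log_2k\ge n$, and let each $X_j$ encode $\log_2k$ Boolean variables.
\end{proof}

For the next reduction, regard each gate as the AND of two \emph{signals}, where a signal is a node or its negation (see Appendix~\ref{app:circuits}).

\begin{theorem}\label{thm:partial}
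$\MCSP^*$ on $n$ variables with threshold $s$ reduces to $\SEP$, and hence to $\MCSP$, in time $2^{O(n+s)}$.
\end{theorem}

\begin{proof}
Let $h$ be the partial function. We check directly whether it has a constant completion, so assume it has none. Number the nodes of a prospective circuit $1,\dots,n+s$, inputs first. Index $y$ by the $M=2(n+s)$ signals. Use two coordinates of $b$ for the wires entering each gate and one for the output wire, and ignore the others. Let $V(y,b)=1$ exactly when one of the following holds.
\begin{enumerate}
\item[(i)] A wire entering some gate has value $1$ in $b$, although $y$ is $0$ on all signals of earlier nodes.
\item[(ii)] Complementary signals have opposite values in $y$, each gate's value in $y$ is the AND of its two wires in $b$, and $h$ is defined on the input values in $y$ and differs there from the output wire.
\end{enumerate}
A map $\sigma$ avoids (i) exactly when every gate reads earlier nodes, as one sees by taking $y$ of weight one. Such a $\sigma$ describes a circuit with $s$ gates, some possibly unused. It avoids (ii) exactly when that circuit agrees with $h$. Apply Lemma~\ref{lem:sel}.
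\end{proof}

\subsection{Base Functions of Linear Size}

\begin{theorem}\label{thm:linear}
There is a constant $c_0$ for which the following are equivalent.
\begin{enumerate}
\item[(a)] Some polynomial-time algorithm is correct on all instances of $\SEP$ with $CC(f)\le c_0n$.
\item[(b)] For every constant $c$, some polynomial-time algorithm is correct on all instances of $\SEP$ with $CC(f)\le cn$.
\item[(c)] $\MCSP$ can be solved in time $2^{O(n+s)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Given (c), we find $CC(f)$ by trying thresholds up to $cn$, and then test whether $CC(g)=CC(f)+m$. This takes time $2^{O(n+m)}$ and gives (b). Clearly (b) implies (a).

Assume (a), and let $(h,s)$ be an instance of $\MCSP$ with $h$ non-constant. Form $V$ as in the proof of Theorem~\ref{thm:partial}. Replacing $V$ by $V\vee(b_j\oplus y_i)$ adds the requirement $\sigma(j)=i$. So with $M^2$ queries to $\SEL$ we can fix $\sigma(1),\sigma(2),\dots$ in turn. We answer the queries using Lemma~\ref{lem:sel} and (a), and accept only if the final $\sigma$ describes a circuit for $h$. Thus we never accept wrongly.

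Suppose $CC(h)\le s$. Then $V$ has a circuit of size $O(M)$: condition (i) uses prefix ORs, and condition (ii) evaluates $h$ once. At most $M$ requirements are present in any query, and each costs four gates. So the complexity of every base function queried is at most an absolute constant times its number of variables. With $c_0$ equal to that constant, all answers are correct and we accept.
\end{proof}

\appendix

\section{Circuits and Gate Elimination}\label{app:circuits}

A \emph{node} is a variable or a gate, and a \emph{signal} is a node or its negation. Since negations are free, we may take every gate to be the AND of two signals. The \emph{fan-out} of a node is the number of gates that read it, with either sign. We write $\pm h$ for ``$h$ or $\neg h$''.

A circuit \emph{supplies} $h$ if one of its signals computes $h$. For a set $\cH$ of non-constant functions, $CC(\cH)$ is the least size of a circuit that supplies all of them. We write $CC(\cH,F)$ for $CC(\cH\cup\{F\})$, and so on. An \emph{output} is a node computing $\pm h$ for some $h\in\cH$. In an optimal circuit no gate is constant, each gate reads two different nodes, and each gate is an output or is read by another gate.

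A restriction \emph{kills} a gate if, under the restriction, the gate or one of the two nodes it reads computes a constant function. A value of a variable \emph{fixes} a gate reading that variable if it sets the signal being read to $0$.

\begin{fact}\label{fact:kill}
Suppose $C$ supplies $\cH$, and a restriction $\rho$ kills $k$ gates and makes no member of $\cH$ constant. Then $CC(\cH|_\rho)\le|C|-k$.
\end{fact}

\begin{proof}
A killed gate is constant or equals one of its input signals. Delete the constant nodes and bypass the other killed gates, in topological order. No surviving gate reads a constant.
\end{proof}

\begin{lemma}\label{lem:elim}
Let $C$ be optimal for $\cH$, and let the variable $c$ have fan-out $d\ge1$. Each value of $c$ kills at least $d$ gates. If neither value makes a member of $\cH$ constant, then some value kills at least $d+1$ gates.
\end{lemma}

\begin{proof}
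The $d$ readers of $c$ are killed. For the second claim, choose the value that fixes the topologically last reader. This gate becomes constant, so it is not an output, and some gate reads it. That gate is killed too, and it does not read $c$.
\end{proof}

\section{Structural Properties of Optimal Circuits}\label{app:structure}

\subsection{Prescribing Wires}

The first lemma plays the role of Wire Detection in \cite{Gaj26}. For $c=(c_0,\dots,c_4)$ let
\[
\Gamma(h;c)=\bigl(\bigl(\bigl((h\vee c_0)\wedge c_1\bigr)\vee c_2\bigr)\wedge c_3\bigr)\vee c_4 .
\]
The \emph{neutral} values of $c_0,\dots,c_4$ are $0,1,0,1,0$, for which $\Gamma=h$.

\begin{lemma}\label{lem:probe}
Let $F$, $h$ and the members of $\cP$ be non-constant functions of variables $X$. Let $c$ be fresh, and put $G=F\oplus\Gamma(h;c)$. If $CC(\cP,F,h)\le CC(\cP,F)+1$, then
\[
CC(\cP,G)=CC(\cP,F,h)+8 .
\]
\end{lemma}

\begin{proof}
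The upper bound uses five gates for $\Gamma$ and three for the XOR. For the lower bound let $K=CC(\cP,F)$. Steps 1 and 2 do not use the hypothesis on $CC(\cP,F,h)$.

\emph{Step 1: $CC(\cP,F\oplus u)\ge K+3$ for a fresh variable $u$.} This is Schnorr's argument \cite{Sch74}. Suppose an optimal circuit reads $u$ at only one gate. The other signal entering that gate is independent of $u$ and is not constant, so it is $0$ for some value of $X$. At that value, flipping $u$ changes no gate, which is impossible. So $u$ has fan-out at least two, and Lemma~\ref{lem:elim} applies.

\emph{Step 2: $CC(\cP,G)\ge K+8$.} Let $C$ be optimal for $\cP\cup\{G\}$, and let $d_i\ge1$ be the fan-out of $c_i$. We show that $|C|\ge K+7+d_i$ for each $i$. We restrict one variable at a time and apply Fact~\ref{fact:kill} and Lemma~\ref{lem:elim}, passing to an optimal circuit after each step. Since $h$ is non-constant, the current function depends on each variable at the moment it is restricted.

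Pair $c_1$ with $c_2$, and $c_3$ with $c_4$. For $i\ge1$, give $c_i$ its neutral value and then do the same for its partner. This saves $d_i+1$ gates and leaves
\[
F\oplus\bigl(((h\vee c_0)\wedge e)\vee e'\bigr),
\]
where $(e,e')$ is the other pair. Some value of $c_0$ saves two more gates, and then $e=0$ saves one. What remains is $F\oplus e'$, which needs $K+3$ gates.

For $i=0$, some value of $c_0$ saves $d_0+1$ gates. Then $c_3=1$, $c_4=0$ and $c_1=0$ save one gate each and leave $F\oplus c_2$.

\emph{Step 3: if $|C|=K+8$, then $C$ supplies $h$.} By Step 2, each $c_i$ has a unique reader $A_i$. These five gates are distinct. Indeed, if $A_i=A_j$ with $i<j$, then some value of $c_i$ would make $G$ independent of $c_j$, and neither value does so.

Call an assignment to $c_0,\dots,c_3$ \emph{good} if it turns $\Gamma$ into $c_4$. By Step 1, a good assignment kills at most five gates. It kills $A_0,\dots,A_3$. It also kills $A_4$: the function $F\oplus c_4$ is sensitive to $c_4$ everywhere, so the other signal entering $A_4$ must be identically $1$. Therefore it kills no other gate.

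Every assignment with $c_3=0$ is good, and so is every assignment with $(c_1,c_2,c_3)=(0,0,1)$. Hence for each $i\le3$, some good assignment fixes $A_i$. It follows that $A_i$ is not an output, so it has a reader, and that all of its readers lie among $A_0,\dots,A_4$. By acyclicity, each of these gates has a path to $A_4$. Moreover, every path from $c$ to a gate outside the five passes through $A_4$.

Ten wires enter the five gates. Five come from $c$ and at least four come from $A_0,\dots,A_3$. So at most one comes from another node $w$. This node precedes $A_4$, so it depends only on $X$. We may therefore write
\[
A_4=\chi(w(X),c),\qquad G=\Psi(X,A_4),
\]
taking $w$ to be constant if there is no such wire. For fixed $X$, the non-constant function $\Gamma(h(X);\cdot)$ is a function of the bit $\chi(w(X),\cdot)$, so it equals $\pm\chi(w(X),\cdot)$. The functions $\Gamma(0;\cdot)$ and $\Gamma(1;\cdot)$ are neither equal nor complementary. Thus $w(X)$ determines $h(X)$. Since $h$ is non-constant, $w=\pm h$.

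\emph{Conclusion.} If $|C|\ge K+9$, then $|C|\ge CC(\cP,F,h)+8$ by hypothesis. Otherwise $C$ supplies $h$, and Step 2 applied to $\cP\cup\{h\}$ gives the same inequality.
\end{proof}

\begin{corollary}\label{cor:probe}
Let $F,h_1,\dots,h_d$ be non-constant. Suppose each $h_i$ is a variable or can be computed by one gate from the variables and $h_1,\dots,h_{i-1}$. Then, for disjoint fresh tuples $c^1,\dots,c^d$,
\[
CC\Bigl(F\oplus\bigoplus_{i=1}^d\Gamma(h_i;c^i)\Bigr)=CC(F,h_1,\dots,h_d)+8d .
\]
\end{corollary}

\begin{proof}
Let $G_i=F\oplus\bigoplus_{l>i}\Gamma(h_l;c^l)$. It is non-constant because it restricts to $F$. Lemma~\ref{lem:probe} gives $CC(h_1,\dots,h_{i-1},G_{i-1})=CC(h_1,\dots,h_i,G_i)+8$ for $i=1,\dots,d$.
\end{proof}

\subsection{One Pointer per Input}

Fix $T\in\cF_r$ with $r\ge2$. Add a variable $t$ and define
\[
B(u,t)=\begin{cases}T(u)&\text{if }t=0,\\ u_1\oplus\dots\oplus u_r&\text{if }t=1.\end{cases}
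\]
Put $S=CC(B)$, so that $S\le CC(T)+O(r)$. Define
\[
F_0(x,z,p,t)=B\bigl(z_1\vee(p_1\wedge x),\ \dots,\ z_r\vee(p_r\wedge x),\ t\bigr).
\]

\begin{lemma}\label{lem:pointer}
We have $CC(F_0)=S+2r$. Every optimal circuit for $F_0$ has gates $A_j=p_j\wedge x$ for $j\in[r]$, and no other gate reads $x$ or any $p_j$.
\end{lemma}

\begin{proof}
The upper bound is immediate. Let $Q$ be the subcube $t=1$, $x=1$, $z=\zero$, on which $F_0=p_1\oplus\dots\oplus p_r$. However we assign some of the $p_j$, the function still depends on the others, as $Q$ shows. It also still restricts to $B$ at $x=0$. By Lemma~\ref{lem:elim}, we can eliminate the $p_j$ one at a time, saving two gates each. Hence $CC(F_0)\ge S+2r$. The same argument gives $CC(F_0|_{p_j=\kappa})\ge S+2r-2$ for every $j$ and $\kappa$.

Take an optimal circuit. By the last bound, no value of $p_j$ kills more than two gates. So $p_j$ has a unique reader $A_j$, by Lemma~\ref{lem:elim}. Let $\kappa_j$ be the value that fixes $A_j$. This value makes $A_j$ constant, so $A_j$ is not the output and has exactly one reader $A_j'$.

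\emph{The $2r$ gates $A_j,A_j'$ are distinct.} All influence of $p_j$ passes along the path $p_j\to A_j\to A_j'$. The two other signals entering this path do not depend on $p_j$. Since $F_0$ is sensitive to $p_j$ at every point of $Q$, both signals are identically $1$ on $Q$. So $A_j$ and $A_j'$ compute $\pm p_j$ on $Q$, which proves distinctness. It also shows that $A_j'$ is not read by $A_i$ or $A_i'$ for $i\ne j$, because on $Q$ those gates read only constants and $\pm p_i$.

\emph{Only the gates $A_j$ can read $x$.} The restriction $x=0$, $p=\kappa$ leaves $B$, so it kills at most $2r$ gates. These must be the gates $A_j$ and $A_j'$, so no other gate reads $x$. Suppose $A_j'$ reads $x$. Then both of its inputs become constant, so it is not the output, and it has a reader. That reader is killed and is not one of the $2r$ gates, a contradiction. Note also that if $A_j$ reads $x$, it reads $x$ unnegated, since that signal is $1$ on $Q$.

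\emph{Every $A_j$ equals $p_j\wedge x$.} Set $p_i=\kappa_i$ when $A_i$ reads $x$, and $p_i=1$ otherwise. All readers of $x$ are now fixed, so the output is independent of $x$. Choose any $j$, and also set $t=1$, $z_j=0$, and $z_i=1$ for $i\neq j$. Then $F_0=\pm(p_j\wedge x)$, so $p_j$ must have been set to $0$. This means that $A_j$ reads $x$ and $\kappa_j=0$.
\end{proof}

\section{Projections Reduce to Simple Extensions}\label{app:reduction}

We prove Theorem~\ref{thm:proj}. Add dummy variables to $R$ so that $r'=r$. This does not change the answer, because a dummy variable used in a projection can be replaced by $1$.

\subsection{The Construction}

We use the variables $x,z,p,t$ of $F_0$ together with $y,q\in\{0,1\}^r$. Let $D$ consist of the $6r$ functions in the table below, where $\mu_1=e_1$ and $\mu=\mu_r$. Each is one gate over the variables and the functions listed before it. The last two columns give their values under two restrictions used in the proof:
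\[
\rho:\ y=\one,\ q=\zero;\qquad\qquad \theta:\ x=1,\ q=\zero,\ z=\zero,\ p=\one,\ t=0 .
\]
\begin{center}
\begin{tabular}{llcc}
Function & Range & Under $\rho$ & Under $\theta$\\ \hline
$v_i=x\wedge y_i$ & $1\le i\le r$ & $x$ & $y_i$\\
$o_i=x\vee q_i$ & $1\le i\le r$ & $x$ & $1$\\
$e_i=o_i\wedge\neg v_i$ & $1\le i\le r$ & $0$ & $\neg y_i$\\
$\mu_i=\mu_{i-1}\vee e_i$ & $2\le i\le r$ & $0$ & $\neg(y_1\wedge\dots\wedge y_i)$\\
$\hat z_j=z_j\wedge\neg\mu$ & $1\le j\le r$ & $z_j$ & $0$\\
$\hat p_j=p_j\vee\mu$ & $1\le j\le r$ & $p_j$ & $1$\\
$\hat t=t\wedge\neg\mu$ & & $t$ & $0$
\end{tabular}
\end{center}
The flag $\mu$ has the property that $\mu=0$ implies $v_i=x$ for all $i$. Define
\[
F=\begin{cases}
F_0(x,z,p,t)&\text{if }\mu=0,\\
T(\zero)&\text{if }\mu=1\text{ and }x=0,\\
R(y)&\text{if }\mu=1\text{ and }x=1,
\end{cases}
\qquad\qquad
g=F\oplus\bigoplus_{h\in D}\Gamma(h;c^h).
\]
Let $g_{T,R}=g$, with $y$ as the extension variables. Let $f_T=f=g|_{y=\one}$. A prime will denote restriction to $y=\one$.

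We have $\mu'=\neg x\wedge(q_1\vee\dots\vee q_r)$. So the third case in the definition of $F$ never occurs in $f$, and $f$ does not depend on the choice of $R$. The function $f$ has $3r+2+30r$ variables. Both tables can be computed in time $2^{O(r)}$.

Every $v_i'$ equals $x$. The other $5r$ members of $D'$ each depend on at least two variables, and they are pairwise distinct up to negation. Indeed, they have different sets of essential variables, except for $o_i'=x\vee q_i$ and $e_i'=\neg x\wedge q_i$, which are neither equal nor complementary. It follows that the $6r$ members of $D$ are also pairwise distinct up to negation, and none is a literal.

Both $f$ and $g$ are non-degenerate. They depend on every variable of every $c^h$, because $h$ and $h'$ are non-constant. Each remaining variable of $g$ is essential for some $h\in D$. Suitable values of the $c$-variables restrict $g$ to $F$ and to $F\oplus h$, and one of these two depends on that variable. The same argument applies to $f$.

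\subsection{The Circuit Complexity of the Construction}

\begin{lemma}\label{lem:multi}
We have $CC(D',F')=S+7r$ and $CC(D,F)\ge S+8r$. Equality holds in the second bound if and only if $R$ is a projection of $T$.
\end{lemma}

\begin{proof}
\emph{Upper bounds.} Put $v_0=x$. For $\pi:[r]\to\{0,\dots,r\}$, compute $D$ and then
\[
B\bigl(\hat z_1\vee(\hat p_1\wedge v_{\pi(1)}),\ \dots,\ \hat z_r\vee(\hat p_r\wedge v_{\pi(r)}),\ \hat t\,\bigr).
\]
This takes $6r+2r+S$ gates. If $\mu=0$, the value is $F_0$. If $\mu=1$, the value is $T(v_{\pi(1)},\dots,v_{\pi(r)})$, which is $T(\zero)$ for $x=0$ and $T(y_{\pi(1)},\dots,y_{\pi(r)})$ for $x=1$. So the circuit computes $F$ whenever $\pi$ projects $T$ to $R$. For any $\pi$, setting $y=\one$ removes the $r$ gates $v_i$ and leaves a circuit supplying $D'$ and $F'$.

\emph{Lower bounds.} Let $C$ supply $D$ and $F$. Choose $6r$ distinct gates that compute the members of $D$ up to sign. Call these gates and the variables \emph{sources}, and call the other gates \emph{working gates}. Under $\rho$, each source becomes a constant or a literal, and $F$ becomes $F_0$. Replacing the sources by these values turns the working gates into a circuit $C_0$ for $F_0$. By Lemma~\ref{lem:pointer}, there are at least $S+2r$ working gates. Hence $CC(D,F)\ge S+8r$. The same argument with $5r$ source gates gives $CC(D',F')\ge S+7r$.

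\emph{The equality case.} Suppose $|C|=S+8r$. No working gate reads a source that is constant under $\rho$, since such a gate could be removed from $C_0$. So $C_0$ is an optimal circuit for $F_0$. By Lemma~\ref{lem:pointer} and the table, the working gates have the following form.
\begin{itemize}
\item For each $j$, a gate $A_j$ is the AND of one of $p_j,\hat p_j$ with some $w_j\in\{x,o_1,\dots,o_r,v_1,\dots,v_r\}$.
\item The only sources read by the other working gates are among the $z_j$, the $\hat z_j$, $t$ and $\hat t$.
\end{itemize}
Let $\pi(j)=i$ if $w_j=v_i$, and $\pi(j)=0$ otherwise.

Now evaluate $C$ under $\theta$, with $y$ arbitrary. The gate $A_j$ takes the value $y_{\pi(j)}$, and $z_j=\hat z_j=t=\hat t=0$. So every working gate has the same value as it has in $C_0$ on the input
\[
x=1,\qquad z=\zero,\qquad t=0,\qquad p_j=y_{\pi(j)}\quad(j\in[r]).
\]
Therefore $F|_\theta=T(y_{\pi(1)},\dots,y_{\pi(r)})$. For $y\ne\one$ we have $\mu=x=1$ under $\theta$, so $F|_\theta=R(y)$. For $y=\one$ we have $R(\one)=T(\one)$ by assumption. Thus $\pi$ projects $T$ to $R$.
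\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
Apply Corollary~\ref{cor:probe} with $d=6r$ to both $f$ and $g$. In the case of $f$, the first $r$ functions in the list are all the variable $x$, which the corollary allows. With Lemma~\ref{lem:multi} we obtain
\[
CC(f)=S+55r,\qquad CC(g)\ge S+56r,
\]
with equality for $g$ exactly when $R$ is a projection of $T$. The function $g$ is non-degenerate and has the key $y=\one$. So it is a simple extension of $f$ exactly in that case. The upper bound constructions work with any circuit for $T$, which gives the last claim of the theorem.
\end{proof}

\section{An Explicit Hard Base Function}\label{app:explicit}

In \emph{succinct} $\SEL$, the function $V$ is given by a circuit. Graph Homomorphism is an example. Let $H$ and $H'$ be loopless graphs on $[M]$, and let $V(y,b)=1$ when $y$ is an independent set of $H'$ and $b$ is not an independent set of $H$. The solutions $\sigma$ are exactly the homomorphisms from $H$ to $H'$. The circuit for $V$ has size linear in the number of edges.

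\begin{theorem}\label{thm:explicit}
There is a sequence $f^\star=\{f^\star_n\}$, with circuits of size $O(n)$ constructible in polynomial time, such that succinct $\SEL$ for circuits with at most $k$ nodes reduces to $f^\star$-$\SEP$ in time $2^{O(k)}$.
\end{theorem}

\begin{proof}
We may assume that $M=k$ and that $V$ has exactly $k$ gates. To arrange this, OR the given $V$ with the test ``$y=\zero$ and $b\neq\zero$'' on the original coordinates. Then add unused coordinates and gates, increasing $k$ by a constant factor if needed. The test keeps the original coordinates of $\sigma$ away from the new ones.

The circuit for $V$ has $6k$ signals. It has $2k+1$ wires, counting the output wire. Let $\tau(j)$ be the signal read by wire $j$. We build a function $T_k$ that depends only on $k$, and encode $\tau$ in $R$.

Let $r'=8k+5$. Divide the coordinates of a vector in $\{0,1\}^{r'}$ into four \emph{guards}, one \emph{address} for each wire, and one coordinate for each signal. Let $P(a)=1$ if the set of zeros of $a$ is empty, is $\{i,i+1\}$ for some $i$, or is $\{1,2,3\}$, and let $P(a)=0$ otherwise. For $a\in\{0,1\}^{r'}$, $c\in\{0,1\}^{2k+1}$ and $b\in\{0,1\}^k$, define $T_k$ and $R$ by the first row that applies:
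\begin{center}
\begin{tabular}{lcc}
Condition on $a$ & $T_k(a,c,b)$ & $R(a)$\\ \hline
some guard is $1$ & $P(a)$ & $P(a)$\\
address $j$ is the only address equal to $1$ & $c_j$ & $a_{\tau(j)}$\\
all addresses are $0$ & $E(a,c,b)$ & $0$\\
otherwise & $0$ & $0$
\end{tabular}
\end{center}
Let $Y$ be the set of the $k$ unnegated signals of the inputs $y$ of $V$. We set $E(a,c,b)=1$ exactly when one of the following holds.
\begin{enumerate}
\item[(i)] Either $a=\zero$ and $b\ne\zero$, or $a$ is the indicator of $Y$ and $b\ne\one$.
\item[(ii)] Complementary signals have opposite values in $a$, each gate's value in $a$ is the AND of its two wires in $c$, the last $k$ inputs of $V$ have the values $b$ in $a$, and the output wire is $1$ in $c$.
\end{enumerate}
Each of these tests has a circuit of size $O(k)$, so $T_k$ does too. Also $R(\one)=T_k(\one)=1$.

Suppose a substitution of variables $u_1,\dots,u_{r'}$ and the constant $1$ turns $T_k$ into $R(u)$. A vector with at most three zeros has a guard equal to $1$, so it falls under the first row. If some $u_i$ were not used in $a$, the input whose only zero is $u_i$ would give $T_k=1$ and $R=0$. So $a$ is a permutation of $u$, and this permutation preserves $P$ on vectors with at most three zeros. It is thus an automorphism of the path $1,2,\dots,r'$ that preserves $\{1,2,3\}$. Hence $a=u$.

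The second row now forces $c_j=u_{\tau(j)}$ for every $j$, since the signal coordinates are unconstrained in that row. Condition (i) forces each $b_j$ to be a variable in $Y$, which defines a map $\sigma$. Condition (ii) then fails everywhere exactly when $V(y,y\circ\sigma)=0$ for all $y$. Conversely, any solution $\sigma$ gives a projection of this form.

The function $T_k$ has $r=11k+6$ inputs. Let $f^\star_n=f_{T_k}$ when $n=33r+2$, and let $f^\star_n$ be the OR function at all other lengths. Theorem~\ref{thm:proj} completes the proof.
\end{proof}

\section{A Simple Extension Solver for Unbounded Fan-out}\label{app:solver}

In this section the output counts as one wire. So the numbers $\ell_\eta$ sum to $2s+1$ in a DeMorgan circuit of size $s$, and $2^{\Phi(F)}=\prod_\eta\ell_\eta!\le\ell^{2s+1}$ when every $\ell_\eta\le\ell$. We use Luks's theorem \cite[Corollary 1.3]{Luks99}: given the truth tables of two functions of $n$ variables, one can decide in time $2^{O(n)}$ whether they are equal up to a permutation of the variables.

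\subsection{The Structure of Optimal Extension Circuits}

Let $f\in\cF_n$ be non-degenerate, with $n\ge1$ and $s=CC(f)$. Let $g\in\cF_{n+m}$ be non-degenerate and have a key to $f$. In a circuit for $g$, a \emph{$Y$-node} is a node whose subcircuit contains only extension variables. A \emph{combiner} is a gate that reads exactly one $Y$-node. The next lemma is the $Y$-tree decomposition of \cite{CDJ26}, with a short counting proof.

\begin{lemma}\label{lem:ytree}
We have $CC(g)\ge s+m$. Suppose equality holds and $G$ is optimal for $g$. Then every $Y$-node of $G$ has fan-out one. Deleting the $Y$-nodes and replacing each combiner by its other input signal gives an optimal circuit for $f$.
\end{lemma}

\begin{proof}
Let an optimal $G$ have $\alpha$ gates that are $Y$-nodes and $\beta$ combiners. Each of the $m+\alpha$ $Y$-nodes has a reader, and exactly $2\alpha+\beta$ wires leave $Y$-nodes. Hence $\alpha+\beta\ge m$, with equality only if all $Y$-nodes have fan-out one. A key kills these $\alpha+\beta$ gates, so $|G|\ge s+\alpha+\beta\ge s+m$.

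If $|G|=s+m$, then $\alpha+\beta=m$ and the key kills no other gate. Suppose it makes some combiner constant, and take the topologically last such combiner. This gate is not the output, so it has a reader. The reader is killed and is not a $Y$-node, so it is a combiner. Both of its inputs are constant, contradicting our choice. Thus under the key each combiner equals its other input signal, and the remaining $s$ gates compute $f$.
\end{proof}

\subsection{The Algorithm}

\begin{theorem}\label{thm:solver}
Let $L$ be a list of optimal circuits for $f$ that contains every optimal circuit up to isomorphism and permutation of inputs. Given $L$, one can decide whether $g\in\cF_{n+m}$ is a simple extension of $f$ in time $2^{O(s+m)}\sum_{F\in L}2^{\Phi(F)}$. This holds in both bases.
\end{theorem}

\begin{proof}
First reject unless $g$ is non-degenerate and has a key. Then, for each $F\in L$, list all circuits obtained by the following choices.
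\begin{enumerate}
\item For each node $\eta$ of $F$, choose an ordered tree with root $\eta$ and $\ell_\eta$ leaves. The other internal vertices are new gates, which serve as combiners. There are at most $m$ of them in total.
\item For each $\eta$, choose a bijection between the leaves of its tree and the wires leaving $\eta$. Each such wire now starts at the parent of its leaf. Each combiner reads its own parent.
\item For each combiner, choose a binary tree of new gates as its second input, with $m$ leaves over all of these trees. Label the leaves with the extension variables in any one fixed order.
\item Choose the sign of every wire.
\end{enumerate}
Steps 1 and 3 choose ordered forests with $O(s+m)$ vertices, since $n\le s+1$. These can be listed as strings of parentheses, so there are $2^{O(s+m)}$ choices. Step 4 also has $2^{O(s+m)}$ choices, and Step 2 has $2^{\Phi(F)}$. For each candidate, compute its truth table and apply Luks's test against $g$. Accept if any test succeeds. The running time is as claimed.

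Every candidate has $s+m$ gates. So acceptance implies $CC(g)\le s+m$, and Lemma~\ref{lem:ytree} shows that $g$ is a simple extension. Conversely, let $g$ be a simple extension with optimal circuit $G$. Following non-$Y$ inputs backwards from a combiner leads to a unique node of the circuit for $f$ given by Lemma~\ref{lem:ytree}. The combiners therefore form trees as in Step 1, and the $Y$-nodes form trees as in Step 3. Hence $G$ is a candidate, up to isomorphism and a permutation of its variables.

In the Red'kin basis, treat NOT gates as nodes. A NOT gate that is a $Y$-node adds one $Y$-node and one wire leaving a $Y$-node, so $\alpha+\beta\ge m$ still holds for the binary gates. Such a gate is also killed by the key, so there are none when $|G|=s+m$. The rest of Lemma~\ref{lem:ytree} is unchanged. In Step 4 we choose AND or OR for each new gate instead of choosing signs.
\end{proof}

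If $s=O(n)$, the list $L$ can be produced in time $2^{O(n)}$, and $\Phi(F)=O(n)$ for all $F\in L$, then the running time is $2^{O(n+m)}$ and $f$-$\SEP\in\PT$. Linear size and constant fan-out imply $\Phi(F)=O(n)$, so this contains the main theorem of \cite{CDJ26}.

\begin{remark}
Theorem~\ref{thm:explicit} shows what it would take to remove the factor $2^{\Phi(F)}$. Fix an optimal circuit for $B$. All the circuits that Appendix~\ref{app:reduction} builds for yes-instances then restrict, under the key, to the same optimal circuit $F$ for $f^\star_n$. They differ only in how the $\Theta(n)$ wires leaving $x$ are shared among the combiners $v_i$. So a $2^{O(s+m)}$-time test of whether $g$ arises from one given circuit $F$ would solve succinct $\SEL$ in time $2^{O(k)}$, with $F$ as advice.
\end{remark}

\end{document}
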